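\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\jt}{\langle t\rangle}

\title[The radial multiplier conjecture]{The radial multiplier conjecture and endpoint local smoothing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The local smoothing estimate for the wave equation is now available in every dimension, with an $\epsilon$-loss. We prove an $\epsilon$-removal theorem for it, valid for cones whose principal curvatures have arbitrary signs. We deduce the conjectured characterization of radial Fourier multipliers of $L^p(\R^d)$ for all $d\ge2$ and $1<p<\frac{2d}{d+1}$.
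\end{abstract}
\maketitle

\section{Introduction}

Let $m$ be a bounded measurable function on $(0,\infty)$, and let $T_m=m(|D|)$ be the associated operator on $\R^d$, $d\ge2$. Fix $\varphi\in C_c^\infty((\frac12,2))$ with $\sum_{j\in\Z}\varphi(2^{-j}s)=1$ for $s>0$. Testing on the dilates of one Schwartz function gives
\begin{equation}\label{nec}
\sup_{s>0}\big\|\mathcal F^{-1}[\varphi(|\cdot|)m(s|\cdot|)]\big\|_{L^p(\R^d)}\le C\|T_m\|_{L^p\to L^p}.
\end{equation}
The \emph{radial multiplier conjecture}, which goes back to Garrig\'os and Seeger \cite{GS} and to Heo, Nazarov and Seeger \cite{HNS}, asserts that \eqref{nec} can be reversed when $1<p<\frac{2d}{d+1}$. In this range it decides the $L^p$ boundedness of every spherical Fourier summation method. It contains the Bochner--Riesz conjecture, and hence \cite{Tao} implies the restriction conjecture for the sphere. The ball multiplier \cite{Fef} shows that \eqref{nec} cannot be reversed for $\frac{2d}{d+1}<p<2$.

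The problems of this family that tolerate a loss of $R^\epsilon$ have advanced quickly. For the hyperbolic paraboloid in $\R^3$, Cho and Lee \cite{CL} proved the restriction estimate for exponents above $3.25$, Demeter and Wu \cite{DW} reached $22/7$, and Temur \cite{Tem} obtained the full range from a geometric theorem of OpenAI. The local smoothing conjecture was proved in the plane by Guth, Wang and Zhang \cite{GWZ}, and in all dimensions in a recent preprint of OpenAI \cite{OAI}; see also \cite{XW}.

The multiplier conjecture tolerates no loss, and much less has been known about it. Its restriction to radial functions was proved in \cite{GS}. The conjecture itself was proved in \cite{HNS} for $d\ge4$ and $p<\frac{2(d-1)}{d+1}$. For multipliers compactly supported away from the origin, Cladek \cite{Cla} reached $p<36/29$ when $d=4$, and restricted strong type for $p<13/12$ when $d=3$. As far as we know, no exponent $p>1$ had been obtained in the plane. Our main result is the full conjecture.

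\begin{thm}\label{radial}
Let $d\ge2$ and $1<p<\frac{2d}{d+1}$. Then
\[
\|T_m\|_{L^p\to L^p}\sim\sup_{s>0}\big\|\mathcal F^{-1}[\varphi(|\cdot|)m(s|\cdot|)]\big\|_{L^p(\R^d)} .
\]
\end{thm}

We also obtain local smoothing with the endpoint regularity. This was proved in \cite{HNS} for $d\ge4$ and $q>\frac{2(d-1)}{d-3}$.

\begin{thm}\label{endpoint}
Let $d\ge2$, $\frac{2d}{d-1}<q<\infty$ and $\alpha=d(\frac12-\frac1q)-\frac12$. Then
\[
\|e^{it\sqrt{-\Delta}}f\|_{L^q(\R^d\times[1,2])}\le C\|f\|_{W^{\alpha,q}}.
\]
\end{thm}

Both results follow from a theorem in which the signs of the curvatures play no role. Let $\rho$ be real, smooth and homogeneous of degree one on $\R^d\setminus\{0\}$, and let $\Gamma$ be an open cone on which $\nabla^2\rho$ has rank $d-1$. For $\chi\in C_c^\infty(\Gamma)$ put
\[
U(t)=\chi(D)e^{it\rho(D)},\qquad \beta=\tfrac{d-1}2,\qquad \jt=1+|t|.
\]

\begin{thm}\label{removal}
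Let $\frac{2d}{d-1}\le q_0<\infty$. Suppose that for all $\chi\in C_c^\infty(\Gamma)$, $\epsilon>0$ and $R\ge1$,
\begin{equation}\label{LS}
\int_{-R}^{R}\|U(t)f\|_{q_0}^{q_0}\,dt\le C_{\chi,\epsilon}R^{\beta(q_0-2)+\epsilon}\|f\|_{q_0}^{q_0}.
\end{equation}
Then for all $\chi\in C_c^\infty(\Gamma)$ and $q_0<q<\infty$,
\begin{equation}\label{goal}
\int_{\R}\|U(t)f\|_q^q\,\jt^{-\beta(q-2)}\,dt\le C\|f\|_q^q.
\end{equation}
\end{thm}

Thus the factor $R^\epsilon$ disappears, and moreover all dyadic ranges of time can be summed.

For $\rho(\xi)=|\xi|$ and $q_0=\frac{2d}{d-1}$, the estimate \eqref{LS} is the rescaled local smoothing theorem. We take it from \cite{GWZ} when $d=2$ and from the preprint \cite{OAI} when $d\ge3$. This is our only use of \cite{OAI}.

For $q_0=\frac{2(d+1)}{d-1}$, the estimate \eqref{LS} holds for every $\rho$ as above \cite{BD,BHS}. So without \cite{OAI} our argument still proves Theorem \ref{radial} completely in the plane, and for $p<\frac{2(d+1)}{d+3}$ when $d\ge3$. It also gives \eqref{goal} for $q>4$ when the level sets of $\rho$ are negatively curved surfaces in $\R^3$. We do not enlarge the known range of \eqref{LS} for such surfaces.

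We now describe the proof. In the spirit of the density decomposition of \cite{HNS}, we reduce to the case where the set on which $U(t)f$ is large is at most one-dimensional in space-time. Two difficulties remain.

First, the decay $\jt^{-\beta}$ is not summable over such a set when $d\le3$. We show that distant points of the set rarely share a wave packet, with a power saving. This is a tangency estimate of the kind introduced by Wolff \cite{Wol}. We use it to divide the energy of $f$ among small cubes, with no loss at any scale.

Second, the set may occupy every scale, so it cannot be split into sparse families as in Tao's $\epsilon$-removal lemma \cite{Tao}. Instead we find a gap of scales separately for each point and each direction, and apply \eqref{LS} below that gap.

Section 2 sets up the wave packets and states a counting estimate for planks. Section 3 reduces the three theorems to an estimate for sets of low density, which is proved in Section 4. The counting estimate is proved in the Appendix.

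We write $A\lesssim B$ for $A\le CB$, and $A\sim B$ if $A\lesssim B\lesssim A$. The cardinality of $E$ is $\#E$, and $N$ denotes an arbitrarily large constant. A point of $\R^{d+1}$ is written $a=(x_a,t_a)$.

\section{Wave packet decomposition}

For $z=(x,t)$, $\omega\in S^{d-1}$ and $R\ge1$ put
\begin{gather*}
\pi_\omega z=x+t\nabla\rho(\omega),\qquad s_\omega z=\omega\cdot\pi_\omega z=x\cdot\omega+t\rho(\omega),\\
|z|_{\omega,R}=|s_\omega z|+R^{-1/2}|\pi_\omega z|+R^{-1}|t|.
\end{gather*}
The unit ball of this norm is a plank of volume $\sim R^{\beta+1}$. The norm decreases in $R$. By Taylor's formula,
\begin{equation}\label{stable}
|z|_{\omega,R}\sim|z|_{\omega',R}\qquad\text{if }|\omega-\omega'|\lesssim R^{-1/2}.
\end{equation}

Fix $\chi$, and a compact set $\Gamma_0\subset\Gamma\cap S^{d-1}$ whose interior contains the directions of $\supp\chi$. Fix also $\zeta\in C_c^\infty(\R^d\setminus\{0\})$ with $0\le\zeta\le1$ and $\zeta=1$ on $\supp\chi$.

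For large $R$, let $\Theta_R$ be a maximal $R^{-1/2}$-separated subset of $S^{d-1}$, and let $\Theta_R^0=\Theta_R\cap\Gamma_0$. The \emph{proportion} of a subset of $\Theta_R$ is $R^{-\beta}$ times its cardinality. Since $\nabla\rho$ is an immersion of the sphere near $\Gamma_0$, for every ball $B$ of radius $r\gtrsim R^{-1/2}$,
\begin{equation}\label{immersion}
\{\theta\in\Theta_R^0:\nabla\rho(\theta)\in B\}\ \text{ has proportion }\lesssim r^{d-1}.
\end{equation}

Let $\chi_\theta$, $\theta\in\Theta_R$, be the usual smooth nonnegative cutoffs, homogeneous of degree zero, to sectors of aperture $O(R^{-1/2})$ about $\theta$. We normalize them so that $\sum_\theta\chi_\theta^2=1$, and write $g_\theta=\chi_\theta(D)g$. For $|t|\lesssim R$, integration by parts as in \cite{SSS} bounds the kernel of $\zeta(D)\chi_\theta(D)e^{it\rho(D)}$ by
\begin{equation}\label{kernel}
C_NR^{-\beta}\big(1+|(x,t)|_{\theta,R}\big)^{-N}.
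\end{equation}
This has integral $O(1)$ in $x$. The same bound holds with another bump function in place of $\zeta$, and with additional sector cutoffs of comparable or larger aperture.

For $g$ with spectrum in $\supp\zeta$, put $\|g\|_{(R)}=\max_{\theta\in\Theta_R}\|g_\theta\|_\infty$. By \eqref{kernel} we have $\|\zeta(D)f\|_{(R)}\lesssim\|f\|_\infty$. Splitting a sector into sectors of aperture $R'^{-1/2}$ gives
\begin{equation}\label{sup}
\|(U(t)g)_\theta\|_\infty\lesssim(R'/R)^\beta\|g\|_{(R')}\qquad(\theta\in\Theta_R,\ R+|t|\lesssim R').
\end{equation}
The hypersurface $\Sigma=\nabla\rho(\Gamma_0)$ has normal $\theta$ at $\nabla\rho(\theta)$. So \eqref{kernel} with $R\sim\jt$ shows that the kernel $K_t$ of $U(t)$ satisfies
\begin{equation}\label{tail}
\int_{\dist(x,-t\Sigma)\ge A}|K_t(x)|\,dx\lesssim\jt^\beta(1+A)^{-N}\qquad(A\ge0).
\end{equation}

A \emph{wave} is a function $v(x,t)=e^{it\rho(D)}g(x)$, where $g\in L^2$ has spectrum in $\supp\zeta$. We put $\|v\|_2=\|g\|_2$. Let $I$ be an interval of length $\sim R$ with center $t_I$. For $\theta\in\Theta_R$ and $G\in L^2(\R^d)$ define the wave
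\[
\cS_\theta G=\zeta(D)\chi_\theta(D)e^{i(t-t_I)\rho(D)}G .
\]
We measure the part of a wave that passes through a point $a\in\R^d\times I$ by
\[
\cN_{R,I}(v,a)=\sum_{\theta\in\Theta_R}\ \sup_{z\in\R^d\times I}\frac{|v_\theta(z)|}{1+|z-a|_{\theta,R}}.
\]
If $Q$ is a cube of side $R$ with time interval $I$, we write $\cN_Q$ and $t_Q$ for $\cN_{R,I}$ and $t_I$.

\begin{lem}\label{packets}
The following statements hold.
\begin{enumerate}
\item If $v$ has spectrum in $\supp\chi$, then $v=\sum_{\theta\in\Theta_R^0}\cS_\theta[v_\theta(\cdot,t_I)]$.
\item $\|\sum_\theta\cS_\theta G_\theta\|_2^2\le\sum_\theta\|G_\theta\|_2^2$ and $\sum_\theta\|v_\theta\|_2^2=\|v\|_2^2$.
\item $\cN_{R,I}(\sum_\theta\cS_\theta G_\theta,a)\lesssim\sum_\theta\sup_y|G_\theta(y)|\,(1+|(y,t_I)-a|_{\theta,R})^{-1}$. The same holds with $\chi(D)\cS_\theta$ in place of $\cS_\theta$.
\item If $R'\le R$ and $I'\subset I$, then $\cN_{R',I'}(v,a)\lesssim\cN_{R,I}(v,a)$.
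\end{enumerate}
\end{lem}

\begin{proof}
Parts (1) and (2) follow from $\sum\chi_\theta^2=1$, Cauchy--Schwarz and Plancherel. Part (3) follows from \eqref{kernel}, \eqref{stable} and the bounded overlap of the sectors.

For (4), let $\theta'\in\Theta_{R'}$ and write $v_{\theta'}=\sum_{\theta\in\Theta_R}(\chi_{\theta'}\chi_\theta)(D)v_\theta$. Apply \eqref{kernel} with $t=0$ to each nonzero term, and use $|z|_{\theta,R}\lesssim|z|_{\theta',R'}$. Each $\theta$ occurs for $O(1)$ values of $\theta'$.
\end{proof}

The next estimate says that a typical plank contains few points of a one-dimensional set. It is important that the hypothesis becomes weaker above the scale $R^{1/2}$.

\begin{prop}[Plank counting]\label{count}
Let $R$ be large and let $E\subset\R^{d+1}$ be finite. Suppose that every ball of radius $r\in[1,R]$ contains at most $\Lambda r\max(1,rR^{-1/2})$ points of $E$. For $R'\ge R$, $A\ge1$ and $M\ge\Lambda$, let $p(a)$ be the proportion of $\theta\in\Theta^0_{R'}$ such that
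\[
\#\{b\in E:|b-a|_{\theta,R}\le A\}\ge M .
\]
Then, with $C$ depending only on $d$, for every $\epsilon>0$,
\[
\sum_{a\in E}p(a)\lesssim_\epsilon A^CR^\epsilon(\Lambda/M)^{1/5}\,\#E.
\]
\end{prop}

We postpone the proof to the Appendix.

\section{Reduction to sets of low density}

\subsection{Summing the frequency scales}
We first deduce Theorems \ref{radial} and \ref{endpoint} from Theorem \ref{removal}. Take $\rho(\xi)=|\xi|$ and $\chi=1$ on $\{\frac12\le|\xi|\le2\}$. Then \eqref{goal} holds for all $\frac{2d}{d-1}<q<\infty$.

Let $A_rg(x)$ be the average of $|g|$ over $B(x,r)$, and let $\mathcal M$ be the Hardy--Littlewood maximal operator. The following lemma is a dual form of the gain for large radii in \cite{HNS}.

\begin{lem}\label{large}
For $\frac{2d}{d-1}<q<\infty$ there is $c>0$ such that, for all $n\ge0$,
\[
\Big(\int_{|t|\ge2^n}\|A_{2^n}U(t)f\|_q^q\,\jt^{-\beta(q-2)}dt\Big)^{1/q}\lesssim2^{-cn}\|f\|_q .
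\]
\end{lem}

\begin{proof}
Consider the sublinear operator $f\mapsto\jt^{-\beta}A_{2^n}U(t)f$, with the measure $\jt^{2\beta}dx\,dt$ on $|t|\ge2^n$. By \eqref{goal} it has norm $O(1)$ at an exponent slightly below $q$. By interpolation it suffices to show that its norm on $L^\infty$ is $O(2^{-n\beta})$.

Let $|f|\le1$ and fix $(x,t)$. The part of $f$ in the shell $\big||y-x|-|t|\big|\le2^{n+2}$ has $L^2$ norm $\lesssim|t|^\beta2^{n/2}$. By Plancherel it contributes $O(|t|^\beta2^{-n\beta})$ to $A_{2^n}U(t)f(x)$. The rest obeys the same bound by \eqref{tail}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{radial}]
Normalize the left side of \eqref{nec} to be $1$, and write $\varphi(s)m(2^js)=\int h_j(t)e^{its}dt$. By the equivalence of conditions in \cite[Theorem 1.1]{GS},
\begin{equation}\label{hj}
\sup_j\int|h_j(t)|^p\jt^{\beta(2-p)}dt\lesssim1 .
\end{equation}
Let $q=p'$. Since $\beta(q-2)>1$, H\"older's inequality gives $\|h_j\|_1\lesssim1$. Put
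\[
T_j=\int h_j(t)\chi(2^{-j}D)e^{it2^{-j}|D|}dt,
\]
and let $T_j^n$ be the part of this integral over $|t|\ge2^n$. By \eqref{hj}, H\"older's inequality, \eqref{goal}, Lemma \ref{large} and scaling,
\begin{equation}\label{Tj}
\|T_jf\|_q\lesssim\|\tilde P_jf\|_q,\qquad\|A_{2^{n-j}}T_j^nf\|_q\lesssim2^{-cn}\|\tilde P_jf\|_q .
\end{equation}
Here the $\tilde P_j$ are Littlewood--Paley projections. They satisfy $\sum_j\|\tilde P_jf\|_q^q\lesssim\|f\|_q^q$.

Let $f$ be a Schwartz function and let $F$ be a finite partial sum of $\sum_jT_jf$. We estimate the mean oscillation of $F$ on $B(x,2^{-k})$.

For $j<k$ the oscillation of $T_jf$ is $\lesssim2^{j-k}\mathcal M(T_jf)(x)$. The operator $\sum_{j\ge k}(T_j-T_j^{j-k})$ is bounded on $L^2$, and for $|y|\ge C2^{-k}$ its kernel is $O(2^{kd}(2^k|y|)^{-N})$. So it contributes $O((\mathcal M|f|^2)^{1/2}(x))$. Hence the sharp function satisfies
\[
F^\#\lesssim(\mathcal M|f|^2)^{1/2}+\sup_j\mathcal M(T_jf)+\sum_{n\ge0}\sup_jA_{2^{n-j}}T_j^nf .
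\]
Bound each supremum by an $\ell^q$ norm and use \eqref{Tj}. The Fefferman--Stein inequality gives $\|F\|_q\lesssim\|f\|_q$. A limiting argument and duality finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{endpoint}]
The low frequencies are harmless. Let $F_j=e^{it|D|}\varphi(2^{-j}|D|)f$, and let $F$ be a finite partial sum of $\sum_{j\ge1}F_j$. For fixed $t\in[1,2]$, the argument above gives
\[
F^\#\lesssim\sup_j\mathcal MF_j+\mathcal M\Big(\sum_{n\ge0}\sup_{j\ge n}A_{2^{n-j}}F_j\Big).
\]
Here balls of radius larger than one are treated by averaging over unit balls. By Lemma \ref{large} and scaling, for $j\ge n$,
\[
\|A_{2^{n-j}}F_j\|_{L^q(\R^d\times[1,2])}\lesssim2^{-cn}2^{j\alpha}\|\tilde P_jf\|_q .
\]
By \eqref{goal}, $F_j$ itself satisfies this bound with $n=0$. Since $\sum_{j\ge1}2^{j\alpha q}\|\tilde P_jf\|_q^q\lesssim\|f\|_{W^{\alpha,q}}^q$, the theorem follows.
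\end{proof}

\subsection{The density of a level set}
We return to a general $\rho$, assume \eqref{LS}, and fix $q>q_0$. For $E\subset\Z^{d+1}$ put
\[
w(E)=\sum_{a\in E}\langle t_a\rangle^{2\beta}.
\]
A set $E\subset\Z^d\times\mathbb N$ has \emph{density at most $\Lambda$} if
\[
\#(E\cap B(a,r))\le\Lambda r\qquad\text{for all }a\in E,\ 1\le r\le t_a/2.
\]

On functions with spectrum in a fixed annulus, $e^{is\rho(D)}$ is bounded on every $L^r$ for $|s|\le1$, and sampling on $\Z^d$ is bounded from $L^r$ to $\ell^r$. So \eqref{LS} remains true with the space-time integral replaced by a sum over lattice points. Conversely, by averaging over translates of the lattice, it suffices to prove the lattice version of \eqref{goal}. We treat $t\ge0$; for $t\le0$ replace $\rho$ by $-\rho$. The main part of the proof is the following theorem.

\begin{thm}\label{mainpart}
Let $0<\epsilon<1$, and let $\lambda$ be a power of two which is large in terms of $\epsilon$. Let $|f|\le1_X$, $u(x,t)=U(t)f(x)$ and $\eta\ge\lambda^{-1}$. Suppose that $E\subset\Z^d\times\mathbb N$ is finite, has density at most $\lambda^{q+3}$, and that $|u(a)|>\eta\langle t_a\rangle^\beta$ on $E$. Then
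\[
w(E)\lesssim_\epsilon\lambda^{C\epsilon}\eta^{-q_0}|X|,
\]
where $C$ depends only on $d$ and $q_0$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{removal}]
Fix $T<\infty$. Let $K$ be the least constant such that
\[
w\big(\{a\in\Z^{d+1}:0\le t_a\le T,\ |u(a)|>\eta\langle t_a\rangle^\beta\}\big)\le K\eta^{-q}|X|
\]
for all $\eta>0$, all $X$ of finite measure and all $|f|\le1_X$. By \eqref{tail}, $K$ is finite, and the level set is empty unless $\eta\lesssim1$. We show that $K\lesssim1$ uniformly in $T$. As $q>q_0$ is arbitrary, the Marcinkiewicz theorem then gives \eqref{goal}.

Given $\eta$, choose a large power of two $\lambda\ge1+K+\eta^{-1}$ comparable to this quantity. By \eqref{LS} and Chebyshev's inequality on dyadic time ranges, for any fixed $C_1$,
\begin{equation}\label{early}
w\big(\{a:0\le t_a\le\lambda^{C_1},\ |u(a)|>\eta\langle t_a\rangle^\beta\}\big)\lesssim_{\epsilon,C_1}\lambda^\epsilon\eta^{-q_0}|X| .
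\end{equation}

Let $E$ be the part of the level set where $t_a>\lambda^2$. For $a\in E$ and $1\le r\le t_a/2$, let $Y$ be the $C(\lambda+r)$-neighborhood of $x_a+t_a\Sigma$. Then $|Y|\lesssim\lambda r\,t_a^{2\beta}$. By \eqref{tail}, replacing $f$ by $f1_Y$ changes $u$ on $B(a,r)$ by $O(\lambda^{-2}t_a^\beta)$. The definition of $K$, applied to $f1_Y$ at level $\eta/2$, gives
\[
\#(E\cap B(a,r))\lesssim K\eta^{-q}\lambda r\le\lambda^{q+2}r .
\]
So Theorem \ref{mainpart} applies to $E$. Together with \eqref{early} it yields
\[
K\lesssim_\epsilon\sup_{\eta\lesssim1}\eta^{q-q_0}(1+K+\eta^{-1})^{C\epsilon}.
\]
For small $\epsilon$ this gives $K\lesssim1+K^{1/2}$, and hence $K\lesssim1$.
\end{proof}

\section{Proof of Theorem \ref{mainpart}}

We use the following \emph{greedy grouping} twice. Fix $\kappa\ge0$, a range of dyadic side lengths, and a finite set $E$. Among the dyadic cubes whose side $h$ lies in the range, choose one that maximizes
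\[
h^{-1-\kappa}\cdot\#\{\text{remaining points in the cube}\}.
\]
Call these points a \emph{group}, remove them, and repeat until no point remains.

A \emph{class} consists of all groups with a given side $h$ and with cardinality in a given dyadic interval $[\mu,2\mu)$. Choose one \emph{representative} from each group. When the first group of a class was chosen, the whole class was still present. Therefore, for $r\ge h$ in the given range,
\begin{equation}\label{greedy}
\text{a ball of radius $r$ contains $\lesssim(r/h)^{1+\kappa}$ representatives of the class.}
\end{equation}

\subsection{Tangency estimate}
In the next lemma each point gives up a small proportion of its planks. Distant points then rarely compete for the remaining ones.

\begin{lem}\label{tangency}
There is $\gamma=\gamma(d)>0$ with the following property. Let $R$ be large and $|I|\sim R$. Let $E\subset\R^d\times I$ be finite, with at most $R^\gamma r$ points in each ball of radius $r\in[1,R]$. Put
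\[
Y_\theta(b)=\{y\in\R^d:|(y,t_I)-b|_{\theta,R}\le R^\gamma\}.
\]
Then there are sets $E_\theta\subset E$, $\theta\in\Theta_R^0$, such that:
\begin{enumerate}
\item $\sum_\theta\#(E\setminus E_\theta)\lesssim R^{\beta-\gamma}\#E$.
\item For each $a\in E$, the directions $\theta$ for which some $b\in E_\theta$ satisfies $|a-b|\ge R^{1-\gamma}$ and $|a-b|_{\theta,R}\le2R^\gamma$ have proportion $\lesssim R^{-\gamma}$.
\item If $|\omega-\theta|\lesssim R^{-1/2}$, then $Y_\theta=\bigcup_{b\in E_\theta}Y_\theta(b)$ occupies a fraction $\lesssim R^{-\gamma}$ of every $1\times R\times\dots\times R$ box in $\R^d$ with short side parallel to $\omega$.
\end{enumerate}
\end{lem}

\begin{proof}
Apply the greedy grouping with $\kappa=0$ and sides in $[R^{1/20},R^{4/5}]$. There are $O(\log^2R)$ classes, and each has $\mu/h\gtrsim R^{-1/20}$. It suffices to treat one class with a power saving better than $R^{-\gamma}$. Put
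\[
G=\min(h,R/h)^{1/2}\ge R^{1/40},\qquad\|z\|_\theta=|z/h|_{\theta,R/h}\le|z|_{\theta,R}.
\]
Note that $\max(h,R^{1/2})=(hR)^{1/2}/G$, and that each group has diameter $O(1)$ in the norm $\|\cdot\|_\theta$.

We put a group with representative $b'$ into $E_\theta$ if fewer than $G^{3/4}$ representatives $b''$ of the class satisfy $\|b''-b'\|_\theta\le R^{2\gamma}$.

(1) We claim that for $h\le r\le R$ the number of representatives in a ball of radius $r$ is
\[
\lesssim R^\gamma G^{1/2}\,\frac rh\,\max\big(1,r(hR)^{-1/2}\big).
\]
For $r\le R^{4/5}$ this follows from \eqref{greedy}. For $r>R^{4/5}$ the number is $\lesssim R^\gamma r/\mu\lesssim R^{\gamma+1/20}r/h$. If $h\le R^{2/5}$, then $r(hR)^{-1/2}\ge R^{1/10}$. Otherwise $G^{1/2}\ge R^{1/20}$. This proves the claim.

Now dilate by $h^{-1}$ and apply Proposition \ref{count} at scale $R/h$, with $A=R^{2\gamma}$ and $M=G^{3/4}$. Since the groups have comparable cardinalities, we obtain (1) with the saving
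\[
R^{C\gamma}G^{-1/20}\le R^{C\gamma-1/800}.
\]

(2) Cover the sphere by $O((R/h)^\beta)$ caps of radius $(h/R)^{1/2}$. Suppose that a cap contains a direction $\theta_0$ as in (2), with corresponding point $b_0\in E_{\theta_0}$. By \eqref{stable}, every $b$ arising from a direction in this cap satisfies $\|b-b_0\|_{\theta_0}\lesssim R^\gamma$. So these points lie in at most $G^{3/4}$ groups.

If $b$ arises from $\theta$ and has representative $b'$, then $|\pi_\theta(a-b')|\lesssim R^\gamma(hR)^{1/2}/G$. This is much smaller than $|a-b'|$, so $|t_a-t_{b'}|\gtrsim R^{1-\gamma}$. Thus $b'$ confines $\nabla\rho(\theta)$ to a ball of radius $CR^{2\gamma}(h/R)^{1/2}/G$. By \eqref{immersion} the total proportion is
\[
\lesssim G^{3/4}(R^{2\gamma}/G)^{d-1}\le R^{2\gamma-1/160}.
\]

(3) Cut the box into boxes $\Pi$ of thickness $1$ and width $\sim(hR)^{1/2}$. The set $\Pi\times\{t_I\}$ has diameter $O(1)$ in $\|\cdot\|_\theta$. As before, the points $b\in E_\theta$ for which $Y_\theta(b)$ meets $\Pi$ lie in at most $G^{3/4}$ groups. The sets $Y_\theta(b)$ from one group lie in a ball of radius $CR^\gamma(hR)^{1/2}/G$. So together they occupy a fraction $\lesssim G^{3/4}(R^\gamma/G)^{d-1}$ of $\Pi$.

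All three savings suffice when $\gamma$ is small.
\end{proof}

\subsection{Orthogonality estimate}
We now divide the energy of $f$ among cubes of side $R$. The constants do not depend on the number of scales between $R$ and the diameter of $E$.

\begin{prop}\label{orth}
Let $R$ be a large power of two, $|f|\le1_X$ and $u(x,t)=U(t)f(x)$. Let $E\subset\Z^{d+1}$ be finite, with $t_a\ge R$ on $E$ and density at most $R^{\gamma/2}$. Then there are a finite family of cubes $Q$ of side $R$, a partition of $E$ into sets $E_Q\subset Q$, and waves $v_Q$ such that
\begin{gather}
\sum_Q\|v_Q\|_2^2\lesssim|X|,\label{energy}\\
\sum_Q\sum_{a\in E_Q}t_a^\beta\,\cN_Q(u-v_Q,a)\lesssim R^{-\gamma/2}w(E).\label{error}
\end{gather}
The cubes are allowed to overlap or repeat.
\end{prop}

\begin{proof}
Let $\delta=\gamma/(10d)$. Choose powers of two with $R_0=R$ and $R_k\sim R_{k-1}^{1+\delta}$. For $k\ge1$ put
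\[
E^k=\{a\in E:R_{k-1}\le t_a<R_k\},\qquad I_k=[-2R_k,2R_k].
\]
We split the indices $k$ into $O(1)$ residue classes and treat the sets $E^k$ of one class at a time. We may thus assume that $R_{k-1}\ge R_i^2$ whenever $i<k$ both belong to the class.

\smallskip
\emph{Step 1: separating the time ranges.}
A ball of radius $r\in[1,R_k]$ contains $\lesssim R^{\gamma/2}R_k^{(d+1)\delta}r$ points of $E^k$. So Lemma \ref{tangency} applies to $E^k$ with scale $R_k$ and interval $I_k$. Using the sets $Y_\theta$ that it provides, put
\[
P_k=\sum_{\theta\in\Theta^0_{R_k}}(\zeta\chi_\theta)(D)\,1_{Y_\theta}\,(\zeta\chi_\theta)(D).
\]
Then $0\le P_k\le1$ on $L^2$.

Let $g_k=\zeta(D)f$ for the first index of the class. If $k'$ is the index following $k$, let $g_{k'}=(1-P_k)g_k$. Since $\|P_kg_k\|_2^2+\|g_{k'}\|_2^2\le\|g_k\|_2^2$, we have
\begin{equation}\label{topenergy}
\sum_k\|P_kg_k\|_2^2\le|X|.
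\end{equation}

By \eqref{kernel} and Lemma \ref{tangency}(3),
\[
\|P_kg\|_{(R')}\lesssim R_k^{-\gamma}\|g\|_{(R_k)}\qquad\text{for }R'\ge R_k^2.
\]
As $\sum_kR_k^{-\gamma}\lesssim R^{-\gamma}$ is small, induction on $k$ gives
\begin{equation}\label{gk}
\|g_k\|_{(R')}\lesssim1,\qquad\|g_k-\zeta(D)f\|_{(R')}\lesssim R^{-\gamma}\qquad(R'\ge R_{k-1}).
\end{equation}

Fix $k$, and put $u'=U(t)g_k$ and $v=U(t)P_kg_k$. If $Q$ is a cube of side $R$ containing $a\in E^k$, then \eqref{gk} and \eqref{sup} with $R'=t_a$ give $\cN_Q(u-u',a)\lesssim R^{-\gamma}t_a^\beta$. So in proving \eqref{error} on $E^k$ we may replace $u$ by $u'$.

Next, observe that
\[
u'-v=\sum_{\theta\in\Theta^0_{R_k}}\chi(D)\cS_\theta\big[(1-1_{Y_\theta})(\zeta\chi_\theta)(D)g_k\big].
\]
If $a\in E_\theta$, then $1-1_{Y_\theta}$ vanishes on $Y_\theta(a)$. By Lemma \ref{packets}(3), Lemma \ref{tangency}(1) and \eqref{gk},
\begin{equation}\label{toperror}
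\sum_{a\in E^k}t_a^\beta\,\cN_{R_k,I_k}(u'-v,a)\lesssim R_k^{2\beta-\gamma}\#E^k\lesssim R_k^{-2\gamma/3}w(E^k).
\end{equation}

\smallskip
\emph{Step 2: passing to smaller cubes.}
Translate the dyadic grid by a uniformly random vector in $\Z^{d+1}\cap[0,R_k)^{d+1}$. For $j<k$, the cubes of level $j$ are the cubes of side $R_j$ in this grid that meet $E^k$. We regard $\R^d\times I_k$ as the only cube of level $k$, and attach to it the wave $v$.

Suppose that $Q$ has level $j\ge1$ and that $v_Q$ has been defined. Apply Lemma \ref{tangency} to $E^k\cap Q$ at scale $R_j$. For a cube $Q'\subset Q$ of level $j-1$ put
\begin{gather*}
Y_{Q',\theta}=\bigcup_{a\in E_\theta\cap Q'}Y_\theta(a)\ \setminus\bigcup_{b\in E_\theta\setminus Q'}Y_\theta(b),\\
P_{Q'}F=\sum_{\theta\in\Theta^0_{R_j}}\cS_\theta\big[1_{Y_{Q',\theta}}F_\theta(\cdot,t_Q)\big],\qquad v_{Q'}=P_{Q'}v_Q.
\end{gather*}
For fixed $\theta$ the sets $Y_{Q',\theta}$ are disjoint. So Lemma \ref{packets}(2) gives
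\[
\sum_{Q'\subset Q}\|v_{Q'}\|_2^2\le\|v_Q\|_2^2,
\]
with constant exactly one. The cubes of level $0$, with $E_Q=E^k\cap Q$, therefore satisfy \eqref{energy} by \eqref{topenergy}.

It remains to estimate
\[
e_j=\sum_{Q\text{ of level }j}\ \sum_{a\in E^k\cap Q}t_a^\beta\,\cN_Q(u'-v_Q,a).
\]
We have $u'-v_{Q'}=P_{Q'}(u'-v_Q)+(u'-P_{Q'}u')$. By Lemma \ref{packets}(3) and (4),
\[
\cN_{Q'}(u'-v_{Q'},a)\lesssim\cN_Q(u'-v_Q,a)+\cN_Q(u'-P_{Q'}u',a).
\]
By \eqref{sup} and \eqref{gk}, $|u'_\theta(\cdot,t_Q)|\lesssim(1+t_a/R_j)^\beta$. Hence Lemma \ref{packets}(1) and (3) give, for $a\in E^k\cap Q'$,
\[
\cN_Q(u'-P_{Q'}u',a)\lesssim(R_j+t_a)^\beta\big(R_j^{-\gamma}+p(a)\big),
\]
where $p(a)$ is the proportion of $\theta\in\Theta_{R_j}^0$ with $Y_\theta(a)\not\subset Y_{Q',\theta}$.

Suppose that $\dist(a,\partial Q')\ge R_j^{1-\gamma}$. Then for each such $\theta$, either $a\notin E_\theta$, or $\theta$ is one of the directions in Lemma \ref{tangency}(2). So the sum of $p(a)$ over these points of $Q$ is $\lesssim R_j^{-\gamma}\#(E^k\cap Q)$. For the other points we use $p(a)\lesssim1$. A given point is of this second kind with probability $\lesssim R_j^{\delta-\gamma}$.

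The numbers $t_a$ and $R_j+t_a$, for $a\in E^k\cap Q$, are all comparable if $j<k$. They vary by a factor $O(R_k^\delta)$ if $j=k$. Taking expectations, we get
\[
\mathbb Ee_{j-1}\le C\,\mathbb Ee_j+CR_j^{-2\gamma/3}w(E^k).
\]
The scales $R_j$ grow doubly exponentially. So together with \eqref{toperror} this gives
\[
\mathbb Ee_0\lesssim\sum_{j\ge1}C^jR_j^{-2\gamma/3}w(E^k)\lesssim R^{-\gamma/2}w(E^k).
\]
Choose a translation with $e_0\le\mathbb Ee_0$, and sum over $k$.
\end{proof}

\subsection{Local estimate}
Let $E,f,u,\eta,\lambda$ be as in Theorem \ref{mainpart}. From now on implicit constants may depend on $\epsilon$. Put
\[
A=\lambda^\epsilon,\qquad J=\lceil16/\epsilon\rceil,\qquad H_j=\lambda^{3\cdot20^j}\quad(0\le j\le J),\qquad\kappa=\frac1{6\cdot20^J}.
\]
Thus $H_{j+1}=H_j^{20}$ and $H_J^{2\kappa}=\lambda$. Choose an integer $M_0$, independent of $\lambda$, such that $\lambda^{M_0}\ge H_J^8$ and $M_0\gamma\ge q+3$. Put
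\[
\ell_*=\lambda^{(q+4+2M_0)/\kappa}.
\]
By \eqref{early} we may assume that $t_a\ge\ell_*^4$ on $E$.

Apply the greedy grouping with exponent $\kappa$ and sides in $[\lambda^{M_0},\ell_*^3]$. A group of side $\ell$ has at least $\lambda^{-2M_0}\ell^{1+\kappa}$ points by maximality. It has at most $\lambda^{q+4}\ell$ points by the density hypothesis. Hence $\ell\le\ell_*$.

There are $O(\log^2\lambda)$ classes, so we may assume that $E$ is a single class. Let $\ell$ be its side and $E'$ its set of representatives. By \eqref{greedy},
\begin{equation}\label{coarse}
\#\big(\ell^{-1}E'\cap B(z,r)\big)\lesssim r^{1+\kappa}\qquad(1\le r\le\ell^2).
\end{equation}
Put $L_j=\ell H_j$. Let $B_j(a)$ be the dyadic cube of side $L_j$ containing $a$; it contains the whole group of $a$.

We will apply Proposition \ref{count} to $\ell^{-1}E'$. The groups have comparable cardinalities, and only pairs of points at distance $\lesssim\ell^3\ll t_a$ will matter. So, working in each time range $[T/2,4T]$, we can state its conclusions for averages over $a\in E$ with the weight $t_a^{2\beta}$. The words ``on average'' refer to this average.

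\subsubsection{Choosing a scale for each direction}
Fix a large constant $N_0=N_0(d)$. For a dyadic cube $B$ of side $L_j$ that meets $E$, define
\[
n_B(\omega,z)=\sum_{b\in E'\cap B}\big(1+\ell^{-1}|s_\omega(z-b)|\big)^{-N_0}.
\]
For $j<J$, let $B^+$ be the dyadic cube of side $L_{j+1}$ containing $B$. Let $\psi:\R\to[0,1]$ be Lipschitz, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Put
\[
\phi_B=\psi\Big(\frac{\log(n_{B^+}/n_B)}{\log A}\Big),\qquad\sigma_B=\phi_B\prod_{B'}(1-\phi_{B'}),
\]
where $B'$ runs over the ancestors of $B$ of sides $L_{j+1},\dots,L_{J-1}$.

These weights have two properties that we need. First, $\sigma_B\ne0$ implies $n_B\ge A^{-2}n_{B^+}$. Since $n_{B^+}$ is the sum of the $n_B$, for each fixed $B^+$ we get
\begin{equation}\label{overlap}
\sum_{B\subset B^+}\sigma_B(\omega,z)\le A^2 .
\end{equation}
Second, the functions $\log n_B$ vary slowly. For $a\in B$,
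\begin{equation}\label{lip}
\begin{aligned}
|\sigma_B(\omega,z)-\sigma_B(\omega,a)|&\lesssim\ell^{-1}|s_\omega(z-a)|,\\
|\sigma_B(\omega,a)-\sigma_B(\omega',a)|&\lesssim H_J|\omega-\omega'|.
\end{aligned}
\end{equation}

For $a\in E$ and $0\le j<J$, define
\[
u^j(a)=\sum_{\theta\in\Theta^0_{L_j^2}}\sigma_{B_j(a)}(\theta,a)\,\big(\chi_\theta^2(D)u\big)(a).
\]

\begin{lem}\label{gap}
$\displaystyle\sum_{a\in E}t_a^\beta\Big|u(a)-\sum_{j<J}u^j(a)\Big|\lesssim\lambda^{-2}w(E)$.
\end{lem}

\begin{proof}
Insert the partition $1=\sum_{\theta_*}\chi_{\theta_*}^2$, $\theta_*\in\Theta_{L_J^2}$, into each $u^j(a)$. By \eqref{sup} and \eqref{kernel}, each resulting term is $O(t_a^\beta L_J^{-2\beta})$. For each $j$ and $\theta_*$, only $O(1)$ values of $\theta$ occur.

By \eqref{lip}, we may replace $\sigma_{B_j(a)}(\theta,a)$ by $\sigma_{B_j(a)}(\theta_*,a)$. The total error is $O(t_a^\beta H_J/\ell)$, which is acceptable. We can then sum in $\theta$, using $\sum\chi_\theta^2=1$, and in $j$, using
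\[
\sum_{j<J}\sigma_{B_j(a)}=1-\prod_{j<J}(1-\phi_{B_j(a)}).
\]
It remains to show that the $\theta_*\in\Theta^0_{L_J^2}$ for which the product is nonzero at $(\theta_*,a)$ have proportion $\lesssim\lambda^{-2}$ on average.

For such $\theta_*$ we have $n_{B_{j+1}(a)}\ge An_{B_j(a)}$ for every $j<J$. Also $n_{B_0(a)}(\theta_*,a)\gtrsim1$. Hence
\[
n_{B_J(a)}(\theta_*,a)\gtrsim A^J\ge\lambda^{16}.
\]
For $b\in B_J(a)$ we have $|(a-b)/\ell|_{\theta_*,H_J^2}\lesssim1+\ell^{-1}|s_{\theta_*}(a-b)|$. So there is an integer $i\ge0$ such that $\gtrsim2^{i(N_0-1)}\lambda^{16}$ points $b\in E'\cap B_J(a)$ satisfy
\[
|(a-b)/\ell|_{\theta_*,H_J^2}\lesssim2^i .
\]

By \eqref{coarse}, Proposition \ref{count} applies at scale $H_J^2$ with $\Lambda\lesssim\lambda$. We choose its loss to be at most $\lambda$. The average proportion is then
\[
\lesssim\sum_{i\ge0}2^{Ci}\,\lambda\,\big(2^{-i(N_0-1)}\lambda^{-15}\big)^{1/5}\lesssim\lambda^{-2},
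\]
provided $N_0$ is large.
\end{proof}

Now fix $j<J$, and write $L=L_j$ and $R=L^2$. Call $\theta\in\Theta_R^0$ \emph{bad} for $a\in E$ if there is $b\in E$ with
\[
L_{j+1}\le|a-b|\le(d+1)R\qquad\text{and}\qquad|a-b|_{\theta,R}\le2A .
\]
Let $p_j(a)$ be the proportion of directions that are bad for $a$.

\begin{lem}\label{bad}
$\sum_{a\in E}t_a^{2\beta}p_j(a)\lesssim\lambda^{-2}w(E)$.
\end{lem}

\begin{proof}
Consider the pairs with $|a-b|\sim\ell H$, where $H$ is dyadic and $H_{j+1}\le H\lesssim\ell H_j^2$. The representative $b'$ of $b$ satisfies
\[
|s_\theta(a-b')|\lesssim\ell,\qquad|\pi_\theta(a-b')|\lesssim AL\le\ell H^{1/10}.
\]
In particular $|(a-b')/\ell|_{\theta,H}\lesssim1$ and $|t_a-t_{b'}|\sim\ell H$.

Discard those $\theta$ for which at least $H^{1/4}$ representatives $b''$ satisfy $|(a-b'')/\ell|_{\theta,H}\le C$, where $C$ is a large constant. By \eqref{coarse} and Proposition \ref{count} with $\Lambda\lesssim H^{1/100}$, these have proportion $\lesssim H^{-1/25}$ on average.

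Cover the sphere by $O(H^\beta)$ caps of radius $H^{-1/2}$. If a cap contains an undiscarded direction, then by \eqref{stable} at most $H^{1/4}$ points $b'$ arise from the whole cap. Each of them confines $\nabla\rho(\theta)$ to a ball of radius $CH^{-9/10}$. This radius is $\gtrsim R^{-1/2}$, because $\ell\ge H_J^8$. By \eqref{immersion}, the undiscarded bad directions have proportion
\[
\lesssim H^{\beta}H^{1/4}H^{-9(d-1)/10}\le H^{-3/20}.
\]
Summing over dyadic $H\ge\lambda^{60}$ proves the lemma.
\end{proof}

\subsubsection{Applying local smoothing}
Apply Proposition \ref{orth} at the scale $R=L^2$. This is allowed since $\lambda^{q+3}\le R^{\gamma/2}$ and $R\le\ell^3$. Fix one of the resulting cubes $Q$. We have $t_a\sim t_Q$ on $E_Q$. By \eqref{sup},
\[
|u_\theta(\cdot,t_Q)|\le V:=C(t_Q/R)^\beta\qquad(\theta\in\Theta_R).
\]
Let $\tilde v_\theta(y)$ equal $(v_Q)_\theta(y,t_Q)$ when this has modulus at most $2V$, and $0$ otherwise. In both cases,
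\begin{equation}\label{trunc}
|\tilde v_\theta(y)-u_\theta(y,t_Q)|\le|(u-v_Q)_\theta(y,t_Q)|.
\end{equation}

Let $B$ be a dyadic cube of side $L$ meeting $E_Q$. Let $Z_{B,\theta}$ be the set of $y$ such that $|(y,t_Q)-a|_{\theta,R}\le A$ for some $a\in E_Q\cap B$ for which $\theta$ is not bad. Put
\[
G_{B,\theta}(y)=\sigma_B(\theta,(y,t_Q))\,1_{Z_{B,\theta}}(y)\,\tilde v_\theta(y),\qquad u_{Q,B}=\sum_{\theta\in\Theta_R^0}\cS_\theta G_{B,\theta}.
\]
We need three properties of these waves.

\smallskip
\emph{Approximation.} Let $a\in E_Q\cap B$. Recall that $(\chi_\theta^2(D)u)(a)=\cS_\theta[u_\theta(\cdot,t_Q)](a)$. With $z=(y,t_Q)$, the bounds \eqref{trunc} and \eqref{lip} give
\[
|G_{B,\theta}(y)-\sigma_B(\theta,a)u_\theta(z)|\lesssim|(u-v_Q)_\theta(z)|+V\ell^{-1}|z-a|_{\theta,R}+V\,1_{y\notin Z_{B,\theta}}.
\]
Unless $\theta$ is bad for $a$, the last term is supported where $|z-a|_{\theta,R}>A$. Integrating against \eqref{kernel} and summing in $\theta$, we get
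\begin{equation}\label{approx}
|u_{Q,B}(a)-u^j(a)|\lesssim\cN_Q(u-v_Q,a)+t_a^\beta\big(\lambda^{-2}+p_j(a)\big).
\end{equation}

\smallskip
\emph{Energy.} Fix $\theta$ and $y$. By the definition of bad directions, the cubes $B$ with $y\in Z_{B,\theta}$ lie within distance $L_{j+1}$ of one another. So they lie in $O(1)$ cubes $B^+$. By \eqref{overlap},
\begin{equation}\label{localenergy}
\sum_B\sum_\theta\|G_{B,\theta}\|_2^2\lesssim A^2\|v_Q\|_2^2 .
\end{equation}

\smallskip
\emph{Local smoothing.} Fix $a_0\in E_Q\cap B$, and let $F=u_{Q,B}(\cdot,t_{a_0}-R)$. On the support of $G_{B,\theta}$ we have $|\pi_\theta((y,t_Q)-a_0)|\lesssim AL$. So \eqref{kernel} gives
\[
|F(x)|\lesssim\sum_{\theta\in\Theta_R^0}\Big(1+\frac{|x-x_{a_0}-R\nabla\rho(\theta)|}{AL}\Big)^{-N}\big(k_\theta*|G_{B,\theta}|\big)(x),
\]
with $k_\theta\ge0$ and $\|k_\theta\|_1\lesssim1$. By \eqref{immersion}, the first factors have sum $O(A^{d-1})$. Hence
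\[
\|F\|_{q_0}^{q_0}\lesssim A^C\sum_\theta\|G_{B,\theta}\|_{q_0}^{q_0}\lesssim A^CV^{q_0-2}\sum_\theta\|G_{B,\theta}\|_2^2 .
\]
The spectrum of $F$ lies in a fixed compact subset of $\Gamma$. We apply the lattice form of \eqref{LS} to $F$, for times up to $2R$. Since $R$ is bounded by a power of $\lambda$, we can make the loss at most $A$. This gives
\begin{equation}\label{localLS}
\sum_{a\in E_Q\cap B}t_a^{-\beta(q_0-2)}|u_{Q,B}(a)|^{q_0}\lesssim A^C\sum_\theta\|G_{B,\theta}\|_2^2 ,
\end{equation}
where the exponent $C$ depends only on $d$ and $q_0$.

\smallskip
We can now finish the proof. Define $F^j(a)=u_{Q,B}(a)$ for $a\in E_Q\cap B$. By \eqref{localLS}, \eqref{localenergy} and \eqref{energy},
\[
\sum_{a\in E}t_a^{-\beta(q_0-2)}|F^j(a)|^{q_0}\lesssim A^C|X| .
\]
By Lemma \ref{gap}, \eqref{approx}, \eqref{error} and Lemma \ref{bad},
\[
\eta\,w(E)\lesssim\sum_{a\in E}t_a^\beta|u(a)|\lesssim\sum_{j<J}\sum_{a\in E}t_a^\beta|F^j(a)|+\lambda^{-2}w(E).
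\]
The last term can be absorbed, because $\eta\ge\lambda^{-1}$ and $\lambda$ is large. H\"older's inequality then gives
\[
\eta\,w(E)\lesssim w(E)^{1-1/q_0}\big(A^C|X|\big)^{1/q_0}.
\]
Since $A=\lambda^\epsilon$, this proves Theorem \ref{mainpart}. \qed

\section{Appendix}

\subsection{Proof of Proposition \ref{count}}
We use decoupling in the way that Pramanik and Seeger \cite{PS} did for restricted X-ray transforms. See also \cite{GGGHMW} for the related application to restricted projections.

Let $q_1=\frac{2(d+1)}{d-1}$ and $p=q_1'$. Then $p-1=\frac{d-1}{d+3}\ge\frac15$.

We recall the decoupling theorem. Cover a compact part of the cone $\{(\xi,\rho(\xi)):\xi\in\Gamma\}$ by the standard boxes of dimensions $\sim1\times\sigma\times\dots\times\sigma\times\sigma^2$, one for each cap $\Omega$ of radius $\sigma$. If $F_\Omega$ has spectrum in the corresponding box, then
\[
\Big\|\sum_\Omega F_\Omega\Big\|_{q_1}\lesssim_\epsilon\sigma^{-(d-1)(\frac12-\frac1{q_1})-\epsilon}\Big(\sum_\Omega\|F_\Omega\|_{q_1}^{q_1}\Big)^{1/q_1}.
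\]
This is due to Bourgain and Demeter \cite{BD} for the light cone; for arbitrary signature see \cite{BD2,BHS}. By duality, if $g_\Omega$ denotes a smooth Fourier projection of $g$ to the box, then
\begin{equation}\label{dualdec}
\sum_\Omega\|g_\Omega\|_p^p\lesssim_\epsilon\sigma^{-(d-1)(1-\frac p2)-\epsilon}\|g\|_p^p .
\end{equation}
The same holds for dilates of the cone and for its reflection through the origin.

Let $\nu$ be counting measure on $E$, and let $P_\omega$ be the unit ball of $|\cdot|_{\omega,R}$. Below, $\omega$ ranges over a compact neighborhood of $\Gamma_0$ in $\Gamma\cap S^{d-1}$. Choose $\Phi_\omega\ge0$ with $\|\Phi_\omega\|_1\lesssim1$ and $\Phi_\omega\gtrsim R^{-\beta-1}$ on $P_\omega$, whose spectrum lies in the unit ball and in the set
\[
|\xi^\perp|\lesssim R^{-1/2},\qquad|\tau-\xi\cdot\nabla\rho(\omega)|\lesssim R^{-1}.
\]
Here $(\xi,\tau)$ is dual to $(x,t)$, and $\xi^\perp$ is the component of $\xi$ orthogonal to $\omega$.

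We average over $z\in a+P_\omega$, and cover $2AP_\omega$ by translates of $P_\omega$. This gives
\begin{align*}
\sum_{a\in E}\nu(a+AP_\omega)^{p-1}&\le|P_\omega|^{-1}\int\nu(z+2AP_\omega)^p\,dz\\
&\lesssim A^CR^{(\beta+1)(p-1)}\|\Phi_\omega*\nu\|_p^p .
\end{align*}
By \eqref{stable} and Chebyshev's inequality, it therefore suffices to prove
\begin{equation}\label{plankLp}
\int\|\Phi_\omega*\nu\|_p^p\,d\omega\lesssim R^\epsilon\big(\Lambda R^{-\beta-1}\big)^{p-1}\#E .
\end{equation}

Decompose $\nu$ into Littlewood--Paley pieces $\nu_r$ with spectrum in $|(\xi,\tau)|\sim r^{-1}$, where $1\le r\lesssim R$ is dyadic. The last piece contains all lower frequencies. We have $\|\nu_r\|_1\lesssim\#E$, and the hypothesis bounds $\|\nu_r\|_\infty$. Thus
\[
\|\nu_r\|_p^p\lesssim\big(\Lambda r^{-d}\max(1,rR^{-1/2})\big)^{p-1}\#E .
\]
Put $\sigma_r=\min(1,rR^{-1/2})$. Since $d\ge2$,
\[
\sigma_r^{d-1}\,\frac rR\cdot r^{-d}\max(1,rR^{-1/2})\le R^{-\beta-1}.
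\]
So \eqref{plankLp} will follow once we show that, for $g=\nu_r$,
\begin{equation}\label{piece}
\int\|\Phi_\omega*g\|_p^p\,d\omega\lesssim R^\epsilon\big(\sigma_r^{d-1}r/R\big)^{p-1}\|g\|_p^p .
\end{equation}

This is trivial for $r\sim R$, so assume that $r\le R/C$. Then $|\xi|\sim r^{-1}$ on the spectrum of $\Phi_\omega*g$. Split $\Phi_\omega$ smoothly into pieces $\Phi_{\omega,\sigma}$ with spectrum in $|\xi^\perp|\sim\sigma/r$, where $\sigma\gtrsim(r/R)^{1/2}$ is dyadic. The lowest piece contains all smaller values of $|\xi^\perp|$. Each piece has $L^1$ norm $O(1)$, and only those with $\sigma\lesssim\sigma_r$ act nontrivially on $g$.

Fix $(\xi,\tau)$ with $|\xi|\sim r^{-1}$. We claim that
\[
\big|\{\omega:\widehat{\Phi_{\omega,\sigma}}(\xi,\tau)\ne0\}\big|\lesssim\sigma^{d-1}\frac r{\sigma^2R}.
\]
Indeed, these $\omega$ lie within $O(\sigma)$ of $\pm\xi/|\xi|$, which proves the claim for the lowest piece. For the other pieces, consider the function $\omega\mapsto\xi\cdot\nabla\rho(\omega)$. By the rank assumption its gradient has size $|\nabla^2\rho(\omega)\xi^\perp|\sim\sigma/r$. Its second derivatives are $O(r^{-1})$, and its value is confined to an interval of length $O(R^{-1})$. The claim follows.

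Let $\Omega$ be a cap of radius $\sigma$. For small $\sigma$ and $\omega\in\Omega$, the spectrum of $\Phi_{\omega,\sigma}*g$ lies in $\pm r^{-1}$ times the box of $\Omega$, because $R^{-1}\lesssim\sigma^2/r$. So we may replace $g$ by its smooth projection $g_\Omega$ to these two boxes. For $\sigma\sim1$ we take $g_\Omega=g$.

The claim and Plancherel's theorem give an $L^2$ bound. Interpolating it with the trivial $L^1$ bound, we obtain
\[
\int_\Omega\|\Phi_{\omega,\sigma}*g\|_p^p\,d\omega\lesssim\sigma^{d-1}\Big(\frac r{\sigma^2R}\Big)^{p-1}\|g_\Omega\|_p^p .
\]
Now sum over $\Omega$ using \eqref{dualdec}. Since $(d-1)\frac p2-2(p-1)=(d-1)(p-1)$, the result is
\[
\int\|\Phi_{\omega,\sigma}*g\|_p^p\,d\omega\lesssim R^\epsilon\big(\sigma^{d-1}r/R\big)^{p-1}\|g\|_p^p .
\]
Summing over dyadic $\sigma\lesssim\sigma_r$ proves \eqref{piece}, and with it the proposition. \qed

\end{document}
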